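\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,right=3cm,bottom=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\IndCoh}{\mathrm{IndCoh}}
\newcommand{\IndL}{\mathrm{IndL}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Dol}{\Gamma_{\mathrm{Dol}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ms}{\mathcal{M}^{ss}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
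\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\rL}{\mathrm{L}}

\title[Dolbeault Geometric Langlands for $GL_r$]{The Dolbeault Geometric Langlands Correspondence for $GL_r$ over Algebraic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective complex curve of genus at least two. We prove the Dolbeault geometric Langlands conjecture of Donagi--Pantev, in the form given by P\u{a}durariu--Toda, for $GL_r$ in every rank, degree and weight, over the whole Hitchin base. The equivalence is built from a theta line bundle and a top symmetric power of a Hecke operator, which we show to be invertible.
\end{abstract}

\maketitle

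\section{Introduction}

\subsection{Background}
In positive characteristic, nonabelian Hodge theory describes the stack of local systems on a curve as a twisted form of a stack of Higgs bundles. This goes back to Ogus--Vologodsky \cite{OV} and Chen--Zhu \cite{CZ1}, and Li--Sun obtained the tame parahoric version \cite{LS}. A main purpose of such a description is the geometric Langlands correspondence \cite{BB,CZ2}, where it is combined with the Fourier--Mukai duality of Hitchin systems. The description of local systems holds over the whole Hitchin base. The duality has been available only over an open part of it, even for $GL_2$ over $\mathbb C$.

Donagi--Pantev conjectured that the duality extends over the whole base, as a classical limit of the geometric Langlands correspondence \cite{DP}. There are two obstacles.
\begin{enumerate}
\item The stack of Higgs bundles is singular and not quasi-compact, so the categories have to be chosen with care. P\u{a}durariu--Toda made the conjecture precise by placing semistable Higgs bundles on one side and a \emph{limit category} on the other \cite[Conjecture 1.1]{PT2}.
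\item Spectral curves can be non-reduced, and there the Poincar\'e bundle is hard to extend.
\end{enumerate}

Arinkin proved the duality for integral spectral curves \cite{Ar}, and Melo--Rapagnetta--Viviani treated fine compactified Jacobians of reduced curves \cite{MRV}. For rank two Higgs bundles twisted by a line bundle of large degree, Li extended the Poincar\'e sheaf \cite{Li}, and P\u{a}durariu--Toda deduced an equivalence when there are no strictly semistable points \cite{PT1}. Toda proved the conjecture with nilpotent singular supports for $GL_2$ over reduced spectral curves \cite{To1}, and for $GL_r$ over spectral curves with type $A$ singularities \cite{To2}. A proof of the twisted analogue for $GL_2$ is announced in \cite{To3}.

Here we prove the conjecture for $GL_r$ with no condition on the rank, the degree, the weight or the spectral curve. We work over $\mathbb C$ and use Hodge modules. Other groups, parahoric level structures and positive characteristic are not treated.

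\subsection{Main Results}
Let $\M_d$ be the derived stack of Higgs bundles of rank $r$ and degree $d$ on $X$, and let $\Ms_d$ be its semistable locus. A subscript $w$ on a category denotes the part on which scalar automorphisms have weight $w$.

We do not extend the Poincar\'e sheaf. On a Jacobian, the Fourier--Mukai transform is a composition of three functors: tensor product with a theta bundle, convolution with its inverse, and tensor product again \cite{Mu}. The convolution is a symmetric power of a Hecke operator, and in this form it makes sense on all of $\M_d$.

\subsubsection{Local Case}
For a perfect complex $\cE$ on $X$, we define kernels $\rS^n(\cE)$ and $\Lambda^n(\cE)$ on the stack of length $n$ sheaves on $T^*X$. They come from the Hodge module on the Grothendieck--Springer resolution, as in Ginzburg's work \cite{Gi}. We compute their leading constant terms, their commutation with Laumon's Eisenstein series, and their product with the universal sheaf (Lemmas~\ref{leading}, \ref{commute} and \ref{serre}).

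\subsubsection{Global Case}
The kernels act on $\coprod_d\M_d$ as Hecke operators. We show that they vanish above the expected rank on complexes with bounded weights (Theorem~\ref{vanishing}). This is a Dolbeault analogue of the vanishing theorem of \cite{FGV,Ga}, and it implies that the top power $\Phi$ is invertible. The first consequence concerns the quasi-BPS categories $\TT(d)_w\subseteq\Coh(\Ms_d)_w$.

\begin{thm}[Theorem~\ref{chi}]
There is an equivalence $\TT(d)_w\cong\TT(d+w)_w$. Consequently, for fixed $r$ the category $\TT(d)_w$ depends only on $\gcd(r,d,w)$.
\end{thm}

This is a categorical form of $\chi$-independence. Hecke operators are applied to its cohomological form in \cite{DHKSV}, and the $SL_2(\mathbb Z)$-symmetry is modelled on that of the elliptic Hall algebra \cite{BS}.

Fix $x\in X$. Let $V_y$ be the fibre of the universal bundle at $y\in X$, let $\Theta$ be the theta bundle, and let $\Phi_\infty$ be the extension of $\Phi$ defined in \S\ref{sect shear}.

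\begin{thm}[Theorem~\ref{main} and Corollary~\ref{nilp}]
For all $r$, $d$ and $w$, the functor $\Psi(F)=\Theta\otimes\Phi_\infty(\Theta\otimes F)|_{\Ms_w}$ is an equivalence
\begin{align*}
\IndL(\M_d)_w\cong\IndCoh(\Ms_w)_{-d}.
\end{align*}
It identifies $\TT(d)_w$ with $\TT(w)_{-d}$, and it identifies the subcategories with nilpotent singular support. For $y\neq x$, it takes the Hecke operator at $y$ to the Wilson operator $V_y\otimes-$.
\end{thm}

\subsection{Structure of the Paper}
Section~\ref{sect pre} fixes notation and states the results that we quote. Section~\ref{sect weights} compares weights with constant terms and Eisenstein series. Section~\ref{sect local} studies the local kernels. Section~\ref{sect global} proves the vanishing theorem and the two theorems above.

\section{Preliminaries}\label{sect pre}
The curve $X$ has genus $g\geq2$, and all functors are derived. On a stack that is not quasi-compact, $\Coh$ and $\IndCoh$ are the limits of these categories over quasi-compact open substacks. Generation allows shifts, cones and summands. The sign $\approx$ means ``isomorphic up to a shift''.

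\subsection*{Higgs complexes}
Let $\X$ be a smooth stack, locally of the form $[Y/H]$. A \emph{Higgs complex} on $\X$ is a quasi-coherent complex on the derived cotangent stack $T^*\X$, that is, a module over $\Sym\,T_\X$. All our complexes are locally bounded below. A complex on $\X$ is a Higgs complex with the zero action.

We use the operations on left $D$-modules, with $D$ replaced by $\Sym\,T$. Thus $F\otimes G$ and $f^*G$ are formed on the underlying $\cO$-modules, and for representable $f\colon\Y\to\X$,
\begin{align*}
f_+F=f_*\big((F\otimes\omega_f)\otimes_{\Sym\,T_\Y}\Sym\,f^*T_\X\big).
\end{align*}
For smooth $f$ this is a shift of relative Dolbeault cohomology, which also defines $f_+$ when $f$ is not representable. Put $\Dol(\X,F)=\Hom(\cO_\X,F)$. These functors are pull-push operations along the usual correspondences between cotangent stacks (see \cite{PT2}). They satisfy composition, transversal base change and the projection formula. Up to shift, $f_+$ is left adjoint to $f^*$ for projective $f$, and right adjoint to it for smooth $f$. Smooth pullback and projective direct image preserve coherence on the cotangent stack.

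If $f$ is projective and $f_*\mathbb Q[\dim\Y]$ is perverse, then $f_+\cO_\Y$ is the associated graded of the corresponding pure Hodge module, and it is a Cohen--Macaulay sheaf \cite{La1,Sa}. A coherent Higgs complex is \emph{graded} if it is equivariant for the scaling of cotangent vectors.

\subsection*{Weights}
Let $G\in\Coh(T^*\X)$, let $\xi$ be a point of $T^*\X$, and let $\lambda$ be a cocharacter of its automorphism group. Choose a chart $Y$, lift $\xi$ to $T_y^*Y$, and let $G_Y\in\Coh(T^*Y)$ be the pullback of $G$. Define
\begin{align*}
h(G;\xi,\lambda)=(\text{largest $\lambda$-weight of }G_Y|_\xi)-(\text{weight of }\det(T_yY)^{>0}),
\end{align*}
with value $-\infty$ if the fibre is zero. By the K\"unneth formula, $h$ is unchanged if $Y$ is replaced by a $\mathbb G_m$-variety smooth over it. So $h$ is independent of the chart and invariant under smooth pullback. It is upper semicontinuous in $\xi$.

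The cocharacter determines a component $\X^\lambda$ of the stack of graded points, a component $\X^{\lambda+}$ of the stack of filtered points, and maps $p\colon\X^{\lambda+}\to\X$ and $q\colon\X^{\lambda+}\to\X^\lambda$. The \emph{constant term} $\CT_\lambda(G)=q_+p^*G$ is decomposed by $\lambda$-weights.

\begin{lem}\label{top}
The weights of $\CT_\lambda(G)$ are at most $j$ if and only if $h(G;\xi,\lambda)\leq j$ for all $\xi\in T^*\X^\lambda$. In this case the weight $j$ part $R_j(G)$ is coherent. In a chart, its fibre at $\xi$ is a shift of the weight $j$ part of $G_Y|_\xi\otimes(\det(T_yY)^{>0})^{-1}$.
\end{lem}

\begin{proof}
\'Etale locally $Y=Y^0\times V^+\times V^-$, according to the signs of the weights. We restrict to $V^-=0$ and take Dolbeault cohomology along $V^+$. This amounts to restricting $G_Y$ to $T^*Y^0\times V^+\times(V^-)^\vee$, twisting by $(\det V^+)^{-1}$, and pushing forward to $T^*Y^0$. The coordinates along the fibres have negative weights. By the graded Nakayama lemma, the top weight part is that of the restriction to $T^*Y^0$. The unipotent radical $\mathfrak u$ of the parabolic of $H$ contributes further factors $\Lambda^a\mathfrak u^\vee\otimes\Sym^b\mathfrak u^\vee$. These have negative weights unless $a=b=0$.
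\end{proof}

\subsection*{Limit categories}
We have $\M_d=T^*\Bun_d$. For a decomposition $\xi=\xi_1\oplus\xi_2$ of a Higgs bundle, write $h(G;\xi_1,\xi_2)$ for the value of $h$ at the cocharacter that scales $\xi_1$. For a quasi-compact open $U\subseteq\M_d$, let $\rL(U)_w\subseteq\Coh(U)_w$ consist of the objects satisfying
\begin{equation}\label{window}
h(G;\xi_1,\xi_2)\leq \mathrm{rk}(\xi_1)\,w/r
\end{equation}
for all decompositions. The tangent weights are roots, so \eqref{window} implies the corresponding bound for every cocharacter. Put
\begin{align*}
\TT(d)_w=\rL(\Ms_d)_w,\qquad \IndL(\M_d)_w=\lim_U\mathrm{Ind}\,\rL(U)_w\subseteq\IndCoh(\M_d)_w.
\end{align*}
The categories of \cite{PT2} are normalized by half-densities. They are obtained from ours by tensoring with
\begin{align*}
\varpi=\det R\Gamma(E)^{r}\otimes\det(E_x)^{-\chi(E)},
\end{align*}
which has the weights of $\omega_{\Bun}^{1/2}$. This does not change $\TT(d)_w$. For a product of semistable stacks, the quasi-BPS category is defined in the same way, with weights proportional to the ranks.

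\begin{thm}[{\cite[Theorem 1.1]{PT1}, \cite[Theorem 1.2]{PT2}, \cite[Theorem 1.1]{To3}}]\label{PT}\hfill
\begin{enumerate}
\item $\TT(d)_w$ is a semiorthogonal component of $\Coh(\Ms_d)_w$. The other components consist of Hall products $p_+q^*A$. Here $A$ is coherent on a product of two semistable stacks of slope $d/r$ and ranks $k$ and $r-k$, and its weight on the subbundle is greater than $kw/r$. All such products are left orthogonal to $\TT(d)_w$.
\item Restriction of limit categories between open unions of Harder--Narasimhan strata has a fully faithful left adjoint $j_!$. If a stratum is closed in $U$, the Hall product sends the quasi-BPS category of its centre into $\rL(U)_w$. The $j_!$-extensions of these objects, together with $j_!\TT(d)_w$, are coherent and compactly generate $\IndL(\M_d)_w$.
\end{enumerate}
\end{thm}

All these subcategories are defined by conditions invariant under scaling, so the projection functors and $j_!$ preserve graded objects. Hence $\TT(d)_w$ and $\IndL(\M_d)_w$ have graded generators.

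\subsection*{Singular supports}
A point of $\mathrm{Sing}(\M_d)$ is a pair $(\xi,\psi)$, where $\psi$ is an endomorphism of the Higgs bundle $\xi$. The subscript $\mathcal N$ imposes that $\psi$ is nilpotent on the singular support.

\begin{thm}[{\cite[\S7, \S8]{AG}, \cite[Proposition 2.1.7]{BNP}}]\label{AG}
Let $f\colon\Y\to U$ be a proper schematic morphism of quasi-smooth quotient stacks. Let $N_f\subseteq\mathrm{Sing}(U)\times_U\Y$ be the kernel of the singular codifferential, and let $\Y'\subseteq\Y$ be closed. The direct images of perfect complexes supported on $\Y'$ generate the category of coherent complexes with singular support in the image of $N_f|_{\Y'}$.
\end{thm}

\section{Comparison: Weights vs. Constant Terms}\label{sect weights}
The definitions and results of this section that concern $\M_d$ apply, with the same proofs, to products of such stacks.

\subsection{Direct Images}
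\begin{lem}\label{cousin}
Let $i\colon\mathcal Z\to\Y$ be a closed immersion of smooth stacks with normal bundle $N$, and let $F$ be a Higgs complex on $\Y$. The local cohomology $\Gamma_{\mathcal Z}F$ has an exhaustive increasing filtration whose quotients are shifts of $i_+(i^*F\otimes\Sym^aN\otimes\Lambda^bN)$, one for each $(a,b)$.
\end{lem}

\begin{proof}
We have $\Gamma_{\mathcal Z}F=F\otimes\Gamma_{\mathcal Z}\cO$. The order of the pole filters $\Gamma_{\mathcal Z}\cO$ by shifts of $\Sym^aN\otimes\det N$, placed on the zero section of the conormal bundle. The Koszul resolution of this section has terms $i_+(\Sym^aN\otimes\Lambda^bN)$. Now use the projection formula.
\end{proof}

The next statement refines the functoriality of limit categories proved in \cite{PT2}.

\begin{prop}\label{funct}
Let $f\colon\Y\to\X$ be a morphism of smooth stacks, and let $f_\nu\colon\Y^\nu\to\X^\lambda$ run over the components above $\X^\lambda$. Let $G$ and $F$ be coherent.
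\begin{enumerate}
\item If $f$ is smooth and $\CT_\lambda G$ has weights at most $j$, then so does $\CT_\nu f^*G$, and $R_j(f^*G)\approx f_\nu^*R_j(G)$.
\item Let $f$ be a closed immersion followed by a smooth projective morphism. If every $\CT_\nu F$ has weights at most $j$, then so does $\CT_\lambda f_+F$. Moreover, $R_j(f_+F)$ has a finite filtration whose quotients are shifts of the $f_{\nu+}R_j(F)$.
\end{enumerate}
The bound in (2) is local on $\X$, so it holds for every projective $f$.
\end{prop}

\begin{proof}
In (1), and in (2) for a closed immersion, adjunction gives the comparison maps. In charts, the functor is the exterior product with $\cO_V$ or with the delta module of a representation $V$. On the moving part of $V$, both have $h=0$ and a one-dimensional top weight space. So Lemma~\ref{top} shows that the maps are isomorphisms.

Let $f$ be smooth and projective. By base change, $p^*f_+F$ is a direct image from $\Y\times_\X\X^{\lambda+}$. The Bia{\l}ynicki-Birula strata of this stack are the $\Y^{\nu+}$. Their normal bundles are filtered by pullbacks of bundles of negative weight on $\Y^\nu$. By Lemma~\ref{cousin}, $\CT_\lambda f_+F$ is filtered by shifts of $f_{\nu+}(\CT_\nu F\otimes\cV)$. For each $\nu$, one term has $\cV=\cO$, and in all the others $\cV$ has negative weight.
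\end{proof}

\subsection{Harder--Narasimhan Strata}
Besides the Harder--Narasimhan strata, we use the \emph{coarse strata} of the unstable locus. A coarse stratum fixes only the rank and degree of the last Harder--Narasimhan quotient $\xi''$. Its centre consists of sums $\xi'\oplus\xi''$. We order these strata by decreasing slope of $\xi''$, and then by increasing rank. Each is closed in the quasi-compact open substack formed by it, the earlier ones and $\Ms_d$. For either kind of stratum, $\lambda$ denotes a cocharacter with strictly decreasing weights on the successive quotients.

The following is the quantization theorem of Teleman and Halpern-Leistner \cite{Te,HL}. We recall the argument in order to check the normalization.

\begin{lem}\label{teleman}
Let $\mathcal Z$ be a stratum that is closed in $U$, and let $B,G\in\Coh(U)$. If $h(G;\xi,\lambda)+h(B;\xi,-\lambda)<0$ at every point $\xi$ of the centre, then $\Hom_U(B,G)=\Hom_{U\setminus\mathcal Z}(B,G)$.
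\end{lem}

\begin{proof}
Near $\xi$, the stack has a $\lambda$-equivariant chart which is a derived zero locus in $W=\Ext^1(\xi,\xi)$. Its obstruction space $\mathrm{End}(\xi)^\vee$ has weights at most zero. On this chart, $\mathcal Hom(B,G)$ is assembled from the complexes $\mathcal Hom_W(B,G)\otimes\Sym^a\mathrm{End}(\xi)^\vee[-2a]$. So its local cohomology along $W^{\geq0}$ has weights at most
\begin{align*}
\max\mathrm{wt}(G|_\xi)-\min\mathrm{wt}(B|_\xi)+\mathrm{wt}\det W^{<0},
\end{align*}
where the fibres are taken on $W$. Passing from $W$ to $T^*Y$ adds the same Koszul factor to both fibres, and shows that this number is $h(G;\xi,\lambda)+h(B;\xi,-\lambda)$. The local cohomology sheaves along $\mathcal Z$ therefore have negative weights, and such sheaves have no cohomology.
\end{proof}

In particular, if $G\neq0$ is supported on $\mathcal Z$, then
\begin{equation}\label{width}
h(G;\xi,\lambda)+h(G;\xi,-\lambda)\geq0\quad\text{at some point of the centre.}
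\end{equation}

\begin{lem}\label{shriek}
Let $F\in\Coh(\M_d)_w$ satisfy \eqref{window}. Then $F\in j_!\TT(d)_w$ if and only if the inequality is strict whenever $\xi_1$ has smaller slope than $\xi_2$.
\end{lem}

\begin{proof}
If these inequalities are strict, Lemma~\ref{teleman} for the coarse strata gives $\Hom(F,-)=\Hom_{\Ms_d}(F,-)$ on $\IndL(\M_d)_w$. Hence $F\in j_!\TT(d)_w$.

Conversely, let $F\in j_!\TT(d)_w$. Call an ordered decomposition $\xi_1\oplus\dots\oplus\xi_s$ \emph{extremal} if the bound on $h(F)$ is attained for a cocharacter with strictly decreasing weights. Merging two neighbouring summands preserves extremality. The extremal decompositions of a given type form the support of the top part $R$ of a constant term. By Lemma~\ref{top}, $R$ satisfies \eqref{window} on each factor.

There is no extremal decomposition into $s\geq2$ semistable summands of strictly increasing slopes. Indeed, $F$ is left orthogonal to the Hall products on the corresponding stratum. Serre duality exchanges $\lambda$ and $-\lambda$. By adjunction, the top part of the constant term of the dual of $F$ is right orthogonal to the quasi-BPS category of the centre. It also lies in that category, so it is zero.

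Next, a summand $\xi_i$ of an extremal decomposition can be replaced by semistable summands of strictly increasing slopes, all between the extreme Harder--Narasimhan slopes of $\xi_i$. To see this, restrict $R$ to the open set where the polygon of each factor lies on or below that of the given summand. Choose a minimal Harder--Narasimhan type of the $i$-th factor in the support. If it is not the semistable type, \eqref{width} shows that the bound is attained for the reversed order.

Suppose now that $\xi_1\oplus\xi_2$ is extremal and that $\xi_1$ has the smaller slope. Replace both summands in this way. Whenever two neighbours have non-increasing slopes, merge them and replace the result. Each step lowers the polygon of partial sums of ranks and degrees, or keeps it and reduces the number of summands. The slopes stay in a fixed interval, so the process ends. The final decomposition has semistable summands of strictly increasing slopes. It has $s\geq2$ because its polygon passes below the chord. This is a contradiction.
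\end{proof}

\subsection{Torus Weights}
For $e\in\mathbb Z^r$, put $e_{\leq k}=e_1+\dots+e_k$, and let $\Pic^e=\prod_i\Pic^{e_i}$ be the product of Picard stacks. For vectors with the same sum, write $e\leq e'$ if $e_{\leq k}\leq e'_{\leq k}$ for all $k$. Pairs of vectors are ordered componentwise.

Let $\CT(G)$ be the constant term for the Borel subgroup. Let $\Sigma(G)$ be the set of pairs $(e,u)$ such that the torus weight $u$ occurs in $\CT(G)$ on $\Pic^e$. We call $G\in\Coh(\M_d)_w$ \emph{$c$-bounded} if it is graded and $u_{\leq k}\leq c$ for all $k<r$ and all $(e,u)\in\Sigma(G)$. It is \emph{bounded} if this holds for some $c$.

\begin{lem}\label{sigma}
Let $G\in\Coh(\M_d)_w$ be graded.
\begin{enumerate}
\item The supremum of $h(G;\xi_1,\xi_2)$ over all $\xi_1$ of rank $k$ and degree $a$ is the supremum of $u_{\leq k}$ over all $(e,u)\in\Sigma(G)$ with $e_{\leq k}=a$.
\item There is $c'=c'(r,g,w,c)$ with the following property. If $G\neq0$ is $c$-bounded, then some $(e,u)\in\Sigma(G)$ has $u_{\leq k}\geq-c'$ for all $k<r$.
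\end{enumerate}
\end{lem}

\begin{proof}
(1) One inequality follows from Lemma~\ref{top} and the transitivity of constant terms. For the other, scale the Higgs field to zero and degenerate both summands to sums of line bundles. This does not decrease $h$. Let $\lambda$ scale $\xi_1$ and put $\rho=(r-1,\dots,0)$. Apply Lemma~\ref{top} to $N\lambda+\rho$ and let $N\to\infty$. This suffices because $\langle\rho,u\rangle$ is bounded above for fixed $e$.

(2) Consider a nonzero graded object on a product of Higgs stacks, and a factor of rank at least two. We claim that this factor has a two-step decomposition with $h(\lambda)+h(-\lambda)\geq-C(r,g)$. If the support lies over the unstable locus of the factor, apply \eqref{width} to the first coarse stratum that it meets. Otherwise the support contains a point that is semistable in this factor. Its underlying bundle lies in a bounded family, up to twisting. So the support contains a point $(E_1\oplus E_2,0)$ for which $\Ext^1(E_1,E_2)$ and $\Ext^1(E_2,E_1)$ have bounded dimension. The definition of $h$ then gives the claim.

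For one of the two orders of the summands, the top part of the constant term thus has weight bounded below. It is again nonzero, coherent and graded. Repeating this at most $r-1$ times proves (2).
\end{proof}

\subsection{Eisenstein Series}
Let $\fB^e$ be Laumon's stack of flags of subsheaves $E_1\subset\dots\subset E_r=E$ in a bundle, where $E_i/E_{i-1}$ has rank one and degree $e_i$ \cite{La2}. The map $p\colon\fB^e\to\Bun$ is projective. The determinants of the quotients give a smooth map $q\colon\fB^e\to\Pic^e$. Put
\begin{align*}
\Eis(A)=p_+q^*A,\qquad \langle A,G\rangle=\Dol(\Bun,\Eis(A)\otimes G)\approx\Dol(\fB^e,q^*A\otimes p^*G).
\end{align*}
We say that $(e,u)$ is \emph{null} for $G$ if $\langle A,G\rangle=0$ for all $A\in\Coh(T^*\Pic^e)$ of weight $-u$.

If $A\in\Perf(\Pic^e)$ has weight $u$, we call $\Eis(A)$ an \emph{Eisenstein object of type $(e,u)$}. It is bounded by Proposition~\ref{funct}. Since $\Hom(\Eis(A),G)\approx\langle A^\vee,G\rangle$, it is left orthogonal to $G$ when $(e,u)$ is null.

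\begin{lem}\label{triang}
Let $G$ be coherent. If no element of $\Sigma(G)$ is $\geq(e,u)$, then $(e,u)$ is null for $G$. A maximal element of $\Sigma(G)$ is not null.
\end{lem}

\begin{proof}
Let $\bar E_j$ be the saturation of $E_j$, and stratify $\fB^e$ by the degrees of the $E_i\cap\bar E_j$. The strata are the stacks $\fB^{\nu+}$ of filtered points for regular dominant cocharacters. They are locally closed because the saturated flag is unique and Quot schemes are proper. The weights of their normal bundles are negative roots.

Each stratum lies over the stack $\Bun_B^{e'}$ of flags of subbundles of some degree $e'\geq e$. Finitely many strata have a given $e'$, and only the open one has $e'=e$. The centre $\fB^\nu$ is a product of $\Pic^{e'}$ with symmetric powers of $X$. The map $\fB^{\nu+}\to\Bun_B^{e'}\times_{\Pic^{e'}}\fB^\nu$ is smooth, since its deformation complex involves only homomorphisms into torsion sheaves. It is therefore an affine bundle, and the weights of its fibre coordinates are negative roots.

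By Lemma~\ref{cousin}, the contribution of the stratum to $\langle A,G\rangle$ is filtered by shifts of
\begin{align*}
\Dol(\fB^\nu,q^*A\otimes\CT(G)\otimes\cV),
\end{align*}
where the weights of $\cV$ are sums of negative roots. Such a term vanishes unless $(e',u')\in\Sigma(G)$ for some $u'\geq u$. Taking the limit over finite open unions of strata gives the first assertion. If $(e,u)$ is maximal, only the open stratum contributes. It gives $\Dol(\Pic^e,A\otimes\CT(G))$, which is nonzero for suitable $A$.
\end{proof}

\begin{lem}\label{generate}
Let $U\subseteq\M_d$ be quasi-compact, open and invariant under scaling.
\begin{enumerate}
\item Eisenstein objects generate the complexes in $\Coh(U)$ supported on the nilpotent cone. Those with $e_{\leq k}>kd/r$ for some $k$ generate the complexes supported on its unstable part.
\item $\Coh(U)$ is generated by objects $\cV\otimes G|_U$, where $\cV\in\Perf(U)$, and $G\in\Coh(\M_d)_0$ is graded and satisfies \eqref{window}. The same holds for $\Coh_{\mathcal N}(U)$, with $G$ of nilpotent singular support.
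\item $\Coh(U)$ is generated by restrictions of bounded objects.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p\colon\fB\to\Bun$ be projective and let $q\colon\fB\to\mathcal Q$ be smooth. The derived conormal stack $\Y$ of $(p,q)$ is quasi-smooth and has a proper map $f$ to $\M_d$. We have $p_+(q^*\cO_{T^*\mathcal Q}\otimes\cV)=f_*(\cV\otimes\omega_p)$. The singular codifferential is the connecting map $H^{-1}(T_\Bun)\to H^0(T_{(p,q)})$. So $N_f$ consists of those $\psi$ that lift to infinitesimal automorphisms in $\fB$ which are trivial in $\mathcal Q$.

(1) Take $\fB=\fB^e$ and let $\mathcal Q$ be a point. The image $Z_e$ of $N_f$ consists of the $(E,\phi,\psi)$ that have a $\psi$-invariant flag of degree $e$ with $\phi(E_i)\subseteq E_{i-1}\otimes\Omega_X$. Over the locus of saturated flags, $\Y$ is affine over an iterated vector bundle stack over $\Pic^e$. Hence $\Perf(\Y|_U)$ is generated by pullbacks from $\Pic^e$, twisted by $\omega_p$, and by complexes supported on non-saturated flags. Saturating the flag shows that the direct images of the latter have singular support in $\bigcup_{e'>e}Z_{e'}$. Only finitely many of these sets meet $\mathrm{Sing}(U)$.

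By Theorem~\ref{AG} and descending induction, the Eisenstein objects of degrees $\geq e$ generate all complexes with singular support in $\bigcup_{e'\geq e}Z_{e'}$. Finally, $\psi$ has constant eigenvalues, commutes with $\phi$, and preserves the Harder--Narasimhan filtration. If $\phi$ is nilpotent, this filtration can therefore be refined to a flag as above. This proves (1).

(2) Let $\fB$ be a stack of partial flags of subsheaves, with quotients of fixed degrees and of ranks $r_i>0$. Let $\mathcal Q$ be the product of the stacks of these quotients, each rigidified by the scalars. For a sheaf $Q_1\oplus Q_2$ with ranks $s_1,s_2$ and degrees $a_1,a_2$, the Koszul complex of the moment map gives
\begin{align*}
h(\cO_{T^*\mathcal Q};Q_1,Q_2)=\chi(Q_2,Q_1)=s_2a_1-s_1a_2+s_1s_2(1-g).
\end{align*}
The bundle $\varpi$ of this quotient has weight $s_2a_1-s_1a_2$. Let $\cV$ be the product of the bundles $\varpi^{-1}$. By Proposition~\ref{funct}, $G=p_+(q^*\cO_{T^*\mathcal Q}\otimes\cV)$ satisfies \eqref{window} with $w=0$. Here $G=f_*\mathcal A$ for a line bundle $\mathcal A$, and $N_f$ consists of those $\psi$ that preserve the flag and act by scalars on its quotients.

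Every geometric point $(\xi,\psi)$ has finite nonempty preimage in some $N_f$. Indeed, choose the $r_i$ to be the ranks of the quotients of a flag made from the kernels of the powers of $\psi-a$, where $a$ runs over the eigenvalues. At the generic point of $X$, the centralizer of $\psi$ has dimension $\sum r_i^2$. So only finitely many generic flags of this type have quotients on which $\psi$ is scalar. Among those preserved by $\phi$, choose one whose saturation has maximal total degree, and use its degrees to define $\fB$. Then every flag in the preimage is saturated, and the preimage is finite.

Let $K\in\IndCoh(U)$ be right orthogonal to all $\Perf(U)\otimes G$. Pass to an affine chart of $U$ that is a derived complete intersection, with graded ring $\mathcal R$ of cohomology operators. On this chart $\Ext^*(G,K)=0$. The sheaf $\mathcal Ext^*(\mathcal A,f^!K)$ is a module over $\mathcal R$ supported on $N_f$, because the cohomology operators of $\Y$ kill $\mathcal A$. Let $t\in\mathcal R$ be homogeneous and such that $N_f$ is finite over $\{t\neq0\}$. After inverting $t$, this sheaf has no higher cohomology and is determined by its sections $\Ext^*(G,K)[t^{-1}]=0$. So $K[t^{-1}]$ is right orthogonal to $f_*\Perf(\Y)$.

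By Theorem~\ref{AG}, the support of $K$ in the sense of \cite{BIK} misses the image of $N_f$ over $\{t\neq0\}$. These sets cover the singularity scheme of the chart. So the support is empty and $K=0$. For the nilpotent version, use the same argument without rigidifying. The scalars are then zero, and the images of the $N_f$ cover $\mathcal N$.

(3) By Grothendieck's embedding of the Quot scheme, $\Perf(U)$ is generated by tensor products of the complexes $R\Gamma(E(nx))$ and their duals. Tensoring with one of these changes each $h(G;\xi_1,\xi_2)$ by at most one. Now apply (2).
\end{proof}

\section{Local Hecke Kernels}\label{sect local}

\subsection{Symmetric and Exterior Powers}
Higgs complexes on the stacks of coherent sheaves on $X$ have an associative Hall product $K_1*K_2=p_+q^*(K_1\boxtimes K_2)$, where $K_1$ is evaluated on the subsheaf. Let $\Tor_n$ be the stack of sheaves of length $n$, and let $\cT$ be the bundle of their global sections. The map $\pi$ from the stack of complete flags to $\Tor_n\times X^n$ is small, and birational onto its image. So $\cP_n=\pi_+\cO$ is the associated graded of an intersection cohomology Hodge module. It is Cohen--Macaulay and $\fS_n$-equivariant.

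Locally $\cP_n$ is the direct image of the structure sheaf of the derived stack
\begin{align*}
Y_n=\{(a,b)\in\mathfrak b^2 : [a,b]=0\text{ in }\mathfrak n\}/B,
\end{align*}
twisted by the inverse of the canonical bundle of the symmetric power $X^{(n)}$ (compare \cite{Gi}). Its support is finite over the irreducible commuting variety and has the same dimension. So it is torsion-free over that variety, of generic rank $n!$. Twisting by the sign if necessary, we arrange that $\fS_n$ acts generically by permuting the sheets of $Y_n$. The isomorphism $\cP_a*\cP_b\cong\cP_{a+b}$ is $\fS_a\times\fS_b$-equivariant, because this holds generically.

For an $\fS_n$-equivariant perfect complex $\cG$ on $X^n$, and for $\cE\in\Perf(X)$, define
\begin{align*}
\kappa(\cG)=\big(\mathrm{pr}_*(\cP_n\otimes\cG)\big)^{\fS_n},\qquad \rS^n(\cE)=\kappa(\cE^{\boxtimes n}),\qquad \Lambda^n(\cE)=\kappa(\cE^{\boxtimes n}\otimes\mathrm{sgn}).
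\end{align*}
Here $\mathrm{pr}_*$ is the ordinary direct image along $T^*X^n$. Equivalently, we tensor $\cP_n$ with $\mathrm{ind}(\cG)=\cG\otimes\omega^{-1}\otimes\Sym\,T$ and apply $\mathrm{pr}_+$. Note that $\rS^n(\cE[\pm1])=\Lambda^n(\cE)[\pm n]$. Let $\sigma\colon X^n\to X^{(n)}$ be the quotient map. On the open set of cyclic torsion sheaves, which is smooth over $X^{(n)}$,
\begin{equation}\label{cyclic}
\kappa(\cG)\text{ is the pullback of }\mathrm{ind}\big((\sigma_*\cG)^{\fS_n}\big).
\end{equation}

\begin{lem}\label{exp}\hfill
\begin{enumerate}
\item A triangle $\cE'\to\cE\to\cE''$ gives a filtration of $\rS^n(\cE)$ with quotients $\rS^a(\cE')*\rS^{n-a}(\cE'')$, in which the terms with larger $a$ are subobjects. The two factors commute up to isomorphism.
\item $\Lambda^n(\cO_x)\approx i_+\cO$, where $i$ is the inclusion of the closed point $\cO_x^{\oplus n}$ of $\Tor_n$.
\end{enumerate}
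\end{lem}

\begin{proof}
For (1), filter $\cE^{\boxtimes n}$ by the complexes induced from $\cE'^{\boxtimes a}\boxtimes\cE''^{\boxtimes(n-a)}$. For (2), the restriction of $\cP_n$ to $(x,\dots,x)$ is the associated graded of the Springer sheaf. By Springer theory, its trivial and sign components correspond, in some order, to the regular orbit and the zero orbit. For $n\geq2$, \eqref{cyclic} shows that the sign component vanishes on the regular orbit.
\end{proof}

\begin{lem}\label{leading}
For a cocharacter that splits a torsion sheaf into summands of lengths $n_1,\dots,n_s$, the constant term of $\rS^n(\cE)$ has weights at most zero, and $R_0\rS^n(\cE)\approx\boxtimes_i\rS^{n_i}(\cE)$.
\end{lem}

\begin{proof}
Proposition~\ref{funct} gives the bound for $\cP_n$. It also filters $R_0\cP_n$ by copies of $\boxtimes_i\cP_{n_i}$, one for each shuffle of the factors of $X^n$. Where the points are distinct, these copies lie in the same degree and are permuted by $\fS_n$. They are Cohen--Macaulay of the same dimension. Their supports meet only where two summands share a point of the surface $T^*X$, which is a condition of codimension two. So there are no extensions between them. Thus $R_0\cP_n$ is induced from $\boxtimes_i\cP_{n_i}$, and the equivariance of this isomorphism can be checked generically. Tensor with $\cE^{\boxtimes n}$, push forward and take invariants.
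\end{proof}

\subsection{Sheaves of Rank One}
For $A\in\Coh(T^*\Pic)$, let $\widetilde A$ be its pullback by the determinant to the stack $\mathcal C$ of all sheaves of rank one. Let $A\cdot K$ be the restriction of $\widetilde A*K$ to line bundles. The next lemma is a classical limit of the commutation of Hecke operators with Eisenstein series \cite{La2,BG}.

\begin{lem}\label{commute}
For a line bundle $\cL$, the complex $\widetilde A*\rS^n(\cL)$ is a direct sum of shifts of
\begin{align*}
\rS^j(\cL)*\big(A\cdot\rS^{n-j}(\cL)\big)^{\sim},\qquad 0\leq j\leq n.
\end{align*}
\end{lem}

\begin{proof}
Let $\Pi_n$ be the direct image on $\mathcal C\times X^n$ of the constant sheaf on the stack of chains $Q_n\subset\dots\subset Q_0=Q$ with quotients of length one. Let $\Pi'_j$ be the direct image on $\mathcal C\times X^j$ of the constant sheaf on the stack of chains $T_1\subset\dots\subset T_j\subset Q$, where $T_i$ has length $i$. Both stacks are smooth.

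The second map is small. Indeed, its source has dimension $\dim\mathcal C-j$. The pairs of chains for which $T_j+T'_j$ has length $l$ form a stack of dimension at most $\dim\mathcal C-l$. For $l=j$ we are reduced to the smallness of $\pi$. So $\Pi'_j$ is a shift of a simple perverse sheaf.

For $n=j=1$, the two fibres over $(Q,z)$ are $\mathbb P^k$ and $\mathbb P^{k-1}$, where $k=\dim\Hom(\cO_z,Q)$. The decomposition theorem and a count of stalks give $\Pi_1=\mathbb Q\oplus\Pi_1'[-2](-1)$. By associativity,
\begin{align*}
\Pi_n=\bigoplus_{I\subseteq\{1,\dots,n\}}\big(\Pi'_I\boxtimes\mathbb Q_{X^{I^c}}\big)[-2|I|](-|I|).
\end{align*}
The summands are simple, lie in one perverse degree, and have distinct supports. So $\fS_n$ permutes them, and the stabilizer of $I$ acts in the natural way up to a character. This character is trivial, as one sees on the top cohomology of the generic fibre $(\mathbb P^1)^{|I|}$. The decomposition is therefore an equivariant one of pure Hodge modules.

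Take associated gradeds. Tensor with $\mathrm{ind}(\cL^{\boxtimes n})$ and with the pullback of $A$ along $(Q,z)\mapsto(\det Q)(-\sum z_i)$. Then integrate over $X^n$ and take invariants.
\end{proof}

\subsection{The Universal Sheaf}
Let $\mathbf T$ be the universal sheaf on $\Tor_n\times X$, and let $\mathbf T_y$ be its derived restriction to $y\in X$. Passing to the last quotient of a flag gives a map, natural in $\cG$,
\begin{align*}
\alpha\colon\kappa(\cG)\otimes\mathbf T_y\to\kappa(\cG|_{X^{n-1}\times y})*\big(\rS^1(\cO_y)\otimes\cT\big).
\end{align*}

\begin{lem}\label{serre}
If $\cG=\cL^{\boxtimes n}$ for a line bundle $\cL$, then $\alpha$ is an isomorphism.
\end{lem}

\begin{proof}
The question is local on $X^{(n)}$, so we may assume that $\cL$ is trivial. We let $y$ vary and push forward along $X$, over which the supports are finite. This replaces $\mathbf T$ by $\cT$. Put $D=\mathrm{pr}_*\cP_n\otimes\cT$. The flag in $\cT$ gives a filtration $D_1\to\dots\to D_n=D$, where $D_i=(\cP_i\otimes\cT)*\cP_{n-i}$ carries an action of $\fS_i\times\fS_{n-i}$. We must show that
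\begin{equation}\label{inv}
D^{\fS_n}\to(D/D_{n-1})^{\fS_{n-1}}
\end{equation}
is an isomorphism. This is clear for $n=1$.

Let $n=2$. Split off the traces and identify $\mathfrak{sl}_2$ with $\Sym^2\cT$. Then $Y_2$ is the hypersurface of pairs $c\otimes(s\cdot t)$, where $c\in\mathbb C^2$ and $s,t\in\cT$, and the flag is spanned by $t$. By the Cauchy formula, the degree $k$ part of the direct image of its structure sheaf is $\Sym^k\mathbb C^2$ tensored with the polynomials of bidegree $(k,k)$ in $(s,t)$. There is no higher cohomology, also after twisting by the quotient line. The involution exchanges $s$ and $t$.

So \eqref{inv} sends a symmetric $\cT$-valued polynomial $f$ of bidegree $(k,k)$ to the polynomial $f\wedge t$ of bidegree $(k,k+1)$. If $f\wedge t=0$, then also $f\wedge s=0$, so $f=0$. Both spaces have dimension $(k+1)(k+2)$, and hence \eqref{inv} is an isomorphism. Equivalently, $D_1$ maps isomorphically onto the sign component of $D$.

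Let $n\geq3$. Write $D^{\fS_{n-1}}=D^{\fS_n}\oplus D'$, and let $s$ be the transposition of $n-1$ and $n$. Consider the map $1-s$ from $D^{\fS_{n-1}}$ to the $s$-anti-invariant part of $(D/D_{n-2})^{\fS_{n-2}}$. It factors through $D'$. On $D_{n-1}^{\fS_{n-1}}$ it is the composition of two maps. The first goes to $(D_{n-1}/D_{n-2})^{\fS_{n-2}}$, and is an isomorphism by the case $n-1$. The second is an isomorphism by the case $n=2$.

Thus $D_{n-1}^{\fS_{n-1}}$ is a direct summand of $D'$. Both have generic rank $n(n-1)$, and $D'$ is a torsion-free sheaf. So they are equal, which is equivalent to \eqref{inv} being an isomorphism.
\end{proof}

\section{Dolbeault Geometric Langlands Correspondence}\label{sect global}

\subsection{Vanishing of Hecke Operators}
Consider the stack of inclusions of bundles $E'\subset E$ of colength $n$. Let $a$, $b$ and $t$ send such an inclusion to $E$, $E'$ and $E/E'$. The map $(a,t)$ is smooth, and $b$ is smooth and projective. A kernel $K$ on $\Tor_n$ defines
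\begin{align*}
H_K\colon\Coh(\M_d)_w\to\Coh(\M_{d-n})_w,\qquad H_K(G)=b_+(a^*G\otimes t^*K),
\end{align*}
and $H_{K_1*K_2}=H_{K_1}H_{K_2}$. On a quasi-compact open, $H_K(G)$ depends only on the restriction of $G$ to a quasi-compact open. So $H_K$ extends continuously to $\IndCoh$. We also write $\rS^n(\cE)$ and $\Lambda^n(\cE)$ for the corresponding functors.

By Proposition~\ref{funct} and Lemma~\ref{leading}, these functors preserve every bound $h\leq j$ imposed on all decompositions with given ranks. Moreover,
\begin{equation}\label{coproduct}
R_j(\rS^n(\cE)G)\text{ is filtered by shifts of }\big(\boxtimes_i\rS^{n_i}(\cE)\big)R_j(G),\qquad\textstyle\sum n_i=n.
\end{equation}
For a line bundle $\cL$, both $\rS^n(\cL)$ and $\Lambda^n(\cL)$ are summands of $\rS^1(\cL)^n$. When $n=1$, both maps from the Hecke stack to $\Bun\times X$ are smooth and projective. So $\rS^1(\cL)$ has a left and a right adjoint, each given by the same formula with $a$ and $b$ exchanged, another line bundle and a shift. Hence $\rS^n(\cL)$ and $\Lambda^n(\cL)$ have adjoints on both sides, which preserve graded objects and the bounds on $h$.

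Put $\cL_m=\cO_X((g-1-m)x)$, so that $\chi(\cL_m)=-m$.

\begin{thm}\label{vanishing}
Fix $r$, $w$ and $c$. For $m\gg0$, every $c$-bounded $G\in\Coh(\M_d)_w$ satisfies
\begin{align*}
\rS^n(\cL_m)G=0\ \text{ for }n>rm-w,\qquad\Lambda^n(\cL_{-m})G=0\ \text{ for }n>rm+w.
\end{align*}
The same holds for operators acting on one factor of a product. If $r=1$, the first statement holds for every $G$ as soon as $w\leq m-2g$.
\end{thm}

\begin{proof}
Let $r=1$. By \eqref{cyclic}, the operators are direct images along $X^{(n)}$ of $a^*G$ tensored with a line bundle. In the given ranges $X^{(n)}$ is a $\mathbb P^{n-g}$-bundle over the Picard variety. Along the fibres, $a^*G$ is $\cO(w)$ tensored with a pullback. The total degree on the fibres is $g-1-m+w$ in the first case. It is $m+w-n$ in the second, because the sign component of $\sigma_*\cO$ has degree $-(n+g-1)$. The first number lies in $[-(n-g),-1]$ if $w\leq m-2g$, and the second does if $w\geq2g-m$. So the direct images vanish.

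For general $r$, let $H$ be one of the operators in the statement. Call $\sum_{k<r}u_{\leq k}$ the height of $u$. Let $\mathcal A_j$ be the class of $c$-bounded objects of weight $w$, in any degree, whose weights $u$ all have height at most $j$. By Lemma~\ref{sigma}(2), $\mathcal A_j=0$ for $j<j_0=-(r-1)c'$. Only finitely many $u$ have all $u_{\leq k}\leq c$ and height at least $j_0$. Choose $m$ so that $|u_i|\leq m-2g$ for all of them.

If $\sum n_i>rm\mp w$, then $n_i>m\mp u_i$ for some $i$. By \eqref{coproduct} and the rank one case, $H(\mathcal A_j)\subseteq\mathcal A_{j-1}$ for $j\geq j_0$. The right adjoint $H^R$ preserves each $\mathcal A_j$. Thus $H(H^RH)^iG=0$ for $i\gg0$. But the triangle identity makes $HG$ a retract of $H(H^RH)^iG$, so $HG=0$. The proof for products is the same.
\end{proof}

\subsection{The Top Power}\label{sect shear}
Put $\tau=\Lambda^r(\cO_x)$. By Lemma~\ref{exp}(2), $\tau$ is a shift of the pullback along $E\mapsto E(x)$, and $\Lambda^a(\cO_x)$ acts by zero for $a>r$. So the triangle $\cO_x[-1]\to\cL_{m+1}\to\cL_m$ gives a natural transformation
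\begin{equation}\label{transition}
\tau\,\rS^n(\cL_m)[-r]\to\rS^{n+r}(\cL_{m+1}).
\end{equation}
Its cone is filtered by shifts of $\Lambda^a(\cO_x)\rS^{n+r-a}(\cL_m)$ with $a<r$. Define
\begin{align*}
\Phi_m=\tau^{-m}\,\rS^{rm-w}(\cL_m)[rm-w]\colon\IndCoh(\M_d)_w\to\IndCoh(\M_{d+w})_w,\qquad\Phi_\infty=\operatorname*{colim}_m\Phi_m.
\end{align*}
By Theorem~\ref{vanishing}, this system is eventually constant on $c$-bounded objects. We write $\Phi$ for its value on them.

\begin{prop}\label{invertible}
The functor $\Phi$ is an equivalence between the $c$-bounded objects of $\Coh(\M_d)_w$ and those of $\Coh(\M_{d+w})_w$. If $B$ is bounded and $G$ is coherent, then $\Hom(B,G)=\Hom(\Phi B,\Phi_mG)$ for $m\gg0$.
\end{prop}

\begin{proof}
By Lemma~\ref{exp}, $\Lambda^{2rm}(\cO_{2mx})\cong\tau^{2m}$. The triangle $\cL_{-m}\to\cO_{2mx}\to\cL_m[1]$ filters this functor by $\Lambda^a(\cL_{-m})\rS^b(\cL_m)[b]$ with $a+b=2rm$, and the factors may be taken in either order. On $c$-bounded objects, only $(a,b)=(rm+w,rm-w)$ survives. This proves the first assertion.

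The left adjoint $\Phi_m^L$ preserves $c$-bounded objects, so it is the inverse on them. Hence $\Phi_m^L\Phi_mB\to B$ is an isomorphism, which gives the second assertion.
\end{proof}

\begin{thm}\label{chi}
The functor $\Phi$ induces an equivalence $j_!\TT(d)_w\cong j_!\TT(d+w)_w$. For fixed $r$, the category $\TT(d)_w$ depends only on $\gcd(r,d,w)$.
\end{thm}

\begin{proof}
Let $F\in j_!\TT(d)_w$ be graded. Then $\Phi F$ satisfies \eqref{window}. Apply \eqref{coproduct} to decompositions of ranks $(k,r-k)$, with $j=kw/r$. By Theorem~\ref{vanishing} on the product, only $n_1=km-kw/r$ contributes. This term raises the slopes of both summands by $w/r$. So $\Phi F$ again satisfies the criterion of Lemma~\ref{shriek}. The same argument with exterior powers applies to $\Phi^{-1}$. Since graded objects generate, we get the equivalence.

Tensoring with $\Theta=\det R\Gamma(E\otimes\cL_0)^{-1}$ gives $\TT(d)_w\cong\TT(d)_{w-d}$. Twists by $\cO_X(x)$ and by $\det V_x$ change $d$ and $w$ by $r$. The orbits of $SL_2(\mathbb Z)$ on $(\mathbb Z/r)^2$ are classified by the greatest common divisor with $r$.
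\end{proof}

\subsection{Full Faithfulness}
Put $v=w-d$ and $\mu=w/r$. The weight of $\Theta$ on a summand is minus its degree. So if $F\in\Coh(\M_d)_w$ satisfies \eqref{window}, then $G=\Theta\otimes F$ has weight $v$, and
\begin{equation}\label{slope}
(e+u)_{\leq k}\leq k\mu\qquad\text{for all }(e,u)\in\Sigma(G).
\end{equation}
The complexes $\Phi_mG$ lie on $\M_w$.

Let $B$ be bounded. On a coarse stratum with $\mathrm{rk}\,\xi'=k$ we have $h(G;\xi',\xi'')\leq k\mu-\deg\xi'$, and this tends to $-\infty$ along the strata. By Lemma~\ref{teleman}, there is a quasi-compact open $U_B$ with
\begin{equation}\label{finite}
\Hom(B,-)=\Hom_{U_B}(B,-)\quad\text{on }\Theta\otimes\IndL(\M_d)_w.
\end{equation}

Call a graded complex \emph{positive} if the scaling weights are bounded below in each cohomological degree. If $G$ is also graded, then $\Hom(B,G)$ is positive. Indeed, by \eqref{finite} it is a retract of $\Hom(B,G)$ computed on the cotangent stack of a quasi-compact open of $\Bun$. Let $\mathrm{Kos}$ be the Koszul complex of homogeneous coordinates on the Hitchin base. By the graded Nakayama lemma, a positive complex of modules over the Hitchin base vanishes if its tensor product with $\mathrm{Kos}$ does.

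\begin{prop}\label{key}
Let $B\in\Coh(\M_d)_v$ be bounded and let $G\in\Theta\otimes\IndL(\M_d)_w$. Then $\Phi_\infty$ induces an isomorphism
\begin{align*}
\Hom_{\M_d}(B,G)\cong\Hom_{\Ms_w}(\Phi B,\Phi_\infty G).
\end{align*}
\end{prop}

\begin{proof}
By \eqref{finite}, both sides commute with colimits in $G$. So we may assume that $G$ is coherent and graded.

\emph{Step 1: null pairs.} The projection formula gives $\langle A,H_KG\rangle\approx\Dol(\Bun,(\Eis(A)*K)\otimes G)$. Also, $\Eis(\boxtimes_iA_i)$ is the restriction of $\widetilde A_1*\dots*\widetilde A_r$ to bundles. Apply Lemma~\ref{commute} $r$ times. The terms with a torsion subsheaf vanish on $\Bun$. So for $A$ of weight $-u$ on $\Pic^e$, the complex $\langle A,\Phi_mG\rangle$ is a sum of shifts of $\langle A_n,G\rangle$. Here $\sum n_i=rm-v$, and $A_n$ has weight $-u$ and degrees $e_i-m+n_i$.

By the rank one computation in Theorem~\ref{vanishing}, $A_n=0$ if some $i$ has $u_i\leq m-2g$ and $n_i>m-u_i$. With \eqref{slope} and Lemma~\ref{triang}, this shows that $(e,u)$ is null for $\Phi_mG$ in each of the following cases:
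\begin{enumerate}
\item[(a)] $e_r<\mu$ and $u_r\leq m-2g$;
\item[(b)] all $u_i\leq m-2g$, and $(e-u,u)$ is null for $G$.
\end{enumerate}
The last condition in (b) holds if $e_{\leq k}>k\mu$ for some $k$.

\emph{Step 2: weights on negative line bundles.} By \eqref{slope} and Proposition~\ref{funct}, the partial sums of $e+u$ are bounded above on $\Sigma(\Phi_mG)$. So every element of this set lies below a maximal one. The region (a) is closed upward, and by Lemma~\ref{triang} it contains no maximal element. Hence it does not meet $\Sigma(\Phi_mG)$. By Lemma~\ref{sigma}(1),
\begin{equation}\label{line}
h(\Phi_mG;\xi_1,\xi_2)\leq v-m+2g\quad\text{if $\xi_2$ has rank one and degree less than $\mu$.}
\end{equation}

\emph{Step 3: deep strata.} A semistable Higgs bundle $\xi''$ of rank $s<r$ degenerates, after scaling its Higgs field to zero, to a sum of line bundles $L_1,\dots,L_s$. We can take their degrees within a constant $C(r,g)$ of its slope. Let $U\subseteq\M_w$ be the quasi-compact open where all Harder--Narasimhan slopes are at least $\mu-C$.

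On the centre of a coarse stratum outside $U$, we may apply \eqref{line} to each $L_i$. The cocharacter that scales $\xi'$ is the sum of those that scale the complements of the $L_i$, minus $s-1$ times the central one. By semicontinuity and the definition of $h$,
\begin{align*}
h(\Phi_mG;\xi',\xi'')\leq v-s(m-2g)+\sum_{i\neq l}\dim\Ext^1(L_i,L_l).
\end{align*}
The last sum is bounded in terms of $r$ and $g$. So for every bounded $B'$ on $\M_w$ and $m\gg0$, Lemma~\ref{teleman} gives $\Hom(B',\Phi_mG)=\Hom_U(B',\Phi_mG)$. With Proposition~\ref{invertible}, we obtain
\begin{equation}\label{onU}
\Hom(\Phi^{-1}B',G)=\operatorname*{colim}_m\Hom(B',\Phi_mG)=\Hom_U(B',\Phi_\infty G).
\end{equation}

\emph{Step 4: the remaining strata.} Let $K\in\Coh(U)_v$ be graded. By \eqref{onU} and Lemma~\ref{generate}(3), the complex $\Hom_U(K,\Phi_\infty G)$ is positive. Suppose that $K$ is supported on the unstable locus. By Lemma~\ref{generate}(1), $K\otimes\mathrm{Kos}$ is generated by Eisenstein objects with $e_{\leq k}>k\mu$ for some $k$. These are left orthogonal to $\Phi_\infty G$, by (b) and \eqref{onU}. The Nakayama lemma gives $\Hom_U(K,\Phi_\infty G)=0$.

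Such $K$ generate all complexes supported on the unstable locus. So we may replace $U$ by $\Ms_w$ in \eqref{onU}.
\end{proof}

Define $\Psi(F)=\Theta\otimes\Phi_\infty(\Theta\otimes F)|_{\Ms_w}$. It has weight $v-w=-d$.

\begin{prop}\label{ff}
The functor $\Psi\colon\IndL(\M_d)_w\to\IndCoh(\Ms_w)_{-d}$ is fully faithful.
\end{prop}

\begin{proof}
Consider the perfect complexes
\begin{align*}
\Theta_m=\Sym^{rm-d}R\Gamma(E\otimes\cL_m)[rm-d]\otimes(\det V_x)^{-m}
\end{align*}
on $\Bun_d$. The construction of \eqref{transition} gives maps $\Theta_m\to\Theta_{m+1}$. On each quasi-compact open they are isomorphisms for $m\gg0$, and then $\Theta_m\cong\Theta$ there. A large such open has complement of codimension at least two, so $\operatorname{colim}\Theta_m\cong\Theta$.

Let $F$ be a graded compact generator. Then $G=\Theta\otimes F$ is the colimit in $\IndCoh(\M_d)$ of the bounded objects $B_m=\Theta_m\otimes F$. For $G'\in\Theta\otimes\IndL(\M_d)_w$, Proposition~\ref{key} and the continuity of $\Phi_\infty$ give
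\begin{align*}
\Hom(G,G')=\lim_m\Hom(B_m,G')=\lim_m\Hom_{\Ms_w}(\Phi B_m,\Phi_\infty G')=\Hom_{\Ms_w}(\Phi_\infty G,\Phi_\infty G').
\end{align*}
The general case follows by taking colimits in $F$.
\end{proof}

\subsection{Essential Surjectivity}
\begin{prop}\label{bps}
The functor $\Psi$ maps $j_!\TT(d)_w$ onto $\TT(w)_{-d}$.
\end{prop}

\begin{proof}
Let $t\in\TT(d)_w$ be graded. Put $G=\Theta\otimes j_!t$ and $B=j_!(\Theta\otimes t)$. Let $B'\in j_!\TT(d)_v$. On a coarse stratum with $\mathrm{rk}\,\xi'=k$,
\begin{align*}
h(G;\xi,\lambda)+h(B';\xi,-\lambda)\leq kd/r-\deg\xi'<0.
\end{align*}
So $\Hom(B',G)$ can be computed on $\Ms_d$. This gives a map $B\to G$ that induces isomorphisms on every $\Hom(B',-)$. Let $C$ be the cone of $\Phi B\to\Phi_\infty G$ on $\Ms_w$. By Proposition~\ref{key} and Theorem~\ref{chi}, $C$ is right orthogonal to $\TT(w)_v$. We show that $C=0$, which proves the proposition by Theorem~\ref{chi}.

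By Theorem~\ref{PT}(1), it suffices to show that $\Phi_\infty G$ is right orthogonal to each Hall product $p_+q^*A$ on $\Ms_w$ whose weight on the rank $k$ subbundle exceeds $kv/r$. We may take $A$ graded. The $\Hom$ complex is positive, as in Step 4 above, so we may replace $A$ by $A\otimes\mathrm{Kos}$. By Lemma~\ref{generate}(1), we may then take $A$ to be an exterior product of Eisenstein objects.

In a semistable Higgs bundle, a Higgs subsheaf of the same slope is saturated and semistable, with semistable quotient. So $p_+q^*A$ is the restriction of an Eisenstein object of type $(e,u)$, with $e_{\leq k}=k\mu$ and $u_{\leq k}>kv/r$. Suppose that $(e',u')\in\Sigma(G)$ lies above $(e-u,u)$. By \eqref{slope}, we have $(e'+u')_{\leq k}=k\mu$ and $e'_{\leq k}=(e-u)_{\leq k}<kd/r$. This contradicts Lemma~\ref{shriek} for $j_!t$. So $(e-u,u)$ is null for $G$. The orthogonality now follows from (b) and \eqref{onU}.
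\end{proof}

Let $H_y=\rS^1(\cO_y)$ be the Hecke operator at $y$. It preserves \eqref{window}, so it maps $\IndL(\M_d)_w$ to $\IndL(\M_{d-1})_w$.

\begin{prop}\label{wilson}
For $y\neq x$ and $F\in\IndL(\M_d)_w$, we have $\Psi(H_yF)\cong V_y\otimes\Psi(F)$.
\end{prop}

\begin{proof}
Put $G=\Theta\otimes F$. On the Hecke stack there is a triangle $b^*V_y\to a^*V_y\to t^*\mathbf T_y$. For a modification of length one at $y$ we have $b^*\Theta=a^*\Theta\otimes\cT$. So the kernel $\rS^1(\cO_y)\otimes\cT$ sends $G$ to $\Theta\otimes H_yF$. With $n=rm-v$, Lemma~\ref{serre} gives a triangle
\begin{align*}
V_y\otimes\rS^n(\cL_m)G\to\rS^n(\cL_m)(V_y\otimes G)\to\rS^{n-1}(\cL_m)(\Theta\otimes H_yF).
\end{align*}

These triangles are compatible with \eqref{transition}. Indeed, that map comes from the filtration of $\cL_{m+1}^{\boxtimes(n+r)}$ by the number of factors $\cO_x[-1]$. Since $y\neq x$, this filtration restricts on $X^{n+r-1}\times y$ to the same filtration with one factor fewer. The map $\alpha$ is natural in $\cG$, and it commutes with Hall multiplication on the left by kernels supported at $x$.

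Apply $\tau^{-m}[n]$ and take the colimit over $m$. The object $V_y\otimes G$ has weight $v+1$, and $n>rm-(v+1)$. By Theorem~\ref{vanishing}, the middle colimit vanishes on bounded objects. It then vanishes on $G$, which is built from bounded objects by colimits, as in Proposition~\ref{ff}. Therefore $\Phi_\infty(\Theta\otimes H_yF)\cong V_y\otimes\Phi_\infty G$.
\end{proof}

\begin{thm}\label{main}
The functor $\Psi\colon\IndL(\M_d)_w\to\IndCoh(\Ms_w)_{-d}$ is an equivalence. On compact objects it gives an equivalence of the limit category with $\Coh(\Ms_w)_{-d}$, which commutes with multiplication by functions on the Hitchin base.
\end{thm}

\begin{proof}
Fix $w$ and let $d$ vary. By Proposition~\ref{ff}, the images form a localizing subcategory of $\IndCoh(\Ms_w)$. It contains every $\TT(w)_{-d}$ by Proposition~\ref{bps}. It is stable under $V_y\otimes-$ by Proposition~\ref{wilson}.

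The automorphism group of a polystable Higgs bundle acts faithfully on $V_y$. Moreover, a product of powers of $\Theta$ and $\det V_y$ descends to an ample bundle on the good moduli space. So $\Perf(\Ms_w)$ is generated by the bundles $V_y^{\otimes a}\otimes(\det V_y)^b\otimes\Theta^c$ with $a\geq0$. Tensoring with $\det V_y$ or $\Theta$ permutes the quasi-BPS categories. Hence the image contains $\Perf(\Ms_w)\otimes\TT(w)_0$, and by Lemma~\ref{generate}(2) it is everything.

The correspondence defining $\rS^1(\cL)$ lies over the Hitchin base, and $\rS^n(\cL)$ is a summand of its $n$-th power. So each $\Phi_m$ commutes with multiplication by functions on the base. If $F$ is compact, then $\Psi(F)$ is compact, and so is a retract of a finite stage of the colimit. This gives the last assertion.
\end{proof}

\begin{cor}\label{nilp}
The functor $\Psi$ restricts to an equivalence $\IndL_{\mathcal N}(\M_d)_w\cong\IndCoh_{\mathcal N}(\Ms_w)_{-d}$.
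\end{cor}

\begin{proof}
Smooth pullback and projective direct image transport singular supports along the maps on infinitesimal automorphisms \cite[\S7]{AG}. An endomorphism of $E$ preserving $E'$ is nilpotent if and only if its restriction to $E'$ is. So the Hecke operators, and hence $\Psi$, preserve nilpotent singular support.

The same is true of $j_!$. Indeed, on $U\subseteq T^*[Y/H]$ with $H$ a general linear group, the condition says that the augmentation ideal of $\Sym(\mathfrak h^\vee[-2])^H$ acts nilpotently. This is a condition on $\mathrm{End}_U(j_!t)=\mathrm{End}(t)$.

By the proof of Proposition~\ref{bps}, the image of $\IndL_{\mathcal N}$ therefore contains every graded object of $\TT(w)_{-d}$ with nilpotent singular support. It is also stable under $V_y\otimes-$. We conclude as in Theorem~\ref{main}, using the nilpotent version of Lemma~\ref{generate}(2).
\end{proof}

\begin{thebibliography}{DHKSV}
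\bibitem[Ar]{Ar} D. Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, J. Algebraic Geom. 22 (2013).
\bibitem[AG]{AG} D. Arinkin, D. Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. 21 (2015).
\bibitem[BIK]{BIK} D. Benson, S. Iyengar, H. Krause, \emph{Local cohomology and support for triangulated categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem[BNP]{BNP} D. Ben-Zvi, D. Nadler, A. Preygel, \emph{A spectral incarnation of affine character sheaves}, arXiv:1312.7163.
\bibitem[BB]{BB} R. Bezrukavnikov, A. Braverman, \emph{Geometric Langlands correspondence for $D$-modules in prime characteristic: the $GL(n)$ case}, Pure Appl. Math. Q. 3 (2007).
\bibitem[BG]{BG} A. Braverman, D. Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. 150 (2002).
\bibitem[BS]{BS} I. Burban, O. Schiffmann, \emph{On the Hall algebra of an elliptic curve, I}, Duke Math. J. 161 (2012).
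\bibitem[CZ1]{CZ1} T.-H. Chen, X. Zhu, \emph{Non-abelian Hodge theory for algebraic curves in characteristic $p$}, Geom. Funct. Anal. 25 (2015).
\bibitem[CZ2]{CZ2} T.-H. Chen, X. Zhu, \emph{Geometric Langlands in prime characteristic}, Compos. Math. 153 (2017).
\bibitem[DHKSV]{DHKSV} B. Davison, L. Hennecart, T. Kinjo, O. Schiffmann, E. Vasserot, \emph{Hecke operators on symplectic surfaces and $\chi$-independence}, arXiv:2607.01355.
\bibitem[DP]{DP} R. Donagi, T. Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. 189 (2012).
\bibitem[FGV]{FGV} E. Frenkel, D. Gaitsgory, K. Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).
\bibitem[Ga]{Ga} D. Gaitsgory, \emph{On a vanishing conjecture appearing in the geometric Langlands correspondence}, Ann. of Math. 160 (2004).
\bibitem[Gi]{Gi} V. Ginzburg, \emph{Isospectral commuting variety, the Harish-Chandra $D$-module, and principal nilpotent pairs}, Duke Math. J. 161 (2012).
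\bibitem[HL]{HL} D. Halpern-Leistner, \emph{Derived $\Theta$-stratifications and the $D$-equivalence conjecture}, arXiv:2010.01127.
\bibitem[La1]{La1} G. Laumon, \emph{Sur la cat\'egorie d\'eriv\'ee des $D$-modules filtr\'es}, Lecture Notes in Math. 1016 (1983).
\bibitem[La2]{La2} G. Laumon, \emph{Faisceaux automorphes li\'es aux s\'eries d'Eisenstein}, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press (1990).
\bibitem[Li]{Li} M. Li, \emph{Construction of the Poincar\'e sheaf for higher genus curves}, arXiv:1801.02993.
\bibitem[LS]{LS} M. Li, H. Sun, \emph{Tame parahoric nonabelian Hodge correspondence in positive characteristic over algebraic curves}, arXiv preprint (2021).
\bibitem[MRV]{MRV} M. Melo, A. Rapagnetta, F. Viviani, \emph{Fourier--Mukai and autoduality for compactified Jacobians II}, arXiv:1308.0564.
\bibitem[Mu]{Mu} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981).
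\bibitem[OV]{OV} A. Ogus, V. Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES 106 (2007).
\bibitem[PT1]{PT1} T. P\u{a}durariu, Y. Toda, \emph{Quasi-BPS categories for Higgs bundles}, arXiv:2408.02168.
\bibitem[PT2]{PT2} T. P\u{a}durariu, Y. Toda, \emph{The Dolbeault geometric Langlands conjecture via limit categories}, arXiv:2508.19624.
\bibitem[Sa]{Sa} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).
\bibitem[Te]{Te} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).
\bibitem[To1]{To1} Y. Toda, \emph{A proof of Dolbeault geometric Langlands for $GL_2$ with reduced spectral curves}, arXiv:2602.09359.
\bibitem[To2]{To2} Y. Toda, \emph{The Dolbeault geometric Langlands correspondence for type $A$ groups beyond the elliptic locus}, arXiv:2606.28878.
\bibitem[To3]{To3} Y. Toda, \emph{Semiorthogonal decompositions of limit categories for symmetric stacks}, arXiv:2611.33771.
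\end{thebibliography}

\end{document}
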